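\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\pa}[2]{\paragraph*{(#1)\ #2}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\Gt}{\widetilde{\mathrm{G}}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\Td}{\hat{\mathrm{T}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\tp}{\operatorname{top}}

\begin{document}

\title{A Stable Trace Formula for Reductive Lie Algebras\\
and Poisson Summation on the Adjoint Quotient}
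\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper the trace formula for a reductive Lie algebra over a number field is stabilized term by term, the singular terms included. Its stable constituents are summation formulae of Poisson type on the adjoint quotients of the endoscopic Lie algebras. They hold without any cuspidality condition.
\end{abstract}

\section*{Introduction}

Let $\g$ be the Lie algebra of a reductive group $\G$ over a number field $F$. When the two sides of Poisson's identity
\[
\sum_{X\in\g(F)}f(X)=\sum_{X\in\g(F)}\hat f(X)
\]
are averaged over the adjoint action, they become sums over the rational points $a$ of the adjoint quotient $\A_\G$. Waldspurger \cite{W1} used a simple form of this average to deduce endoscopic transfer from the fundamental lemma. Chaudouard \cite{C1} regularized it for all Schwartz functions and obtained the trace formula $\sum_aJ_a(f)=\sum_aJ_a(\hat f)$.

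For $\mathrm{GL}(n)$ Cheng \cite{Cheng} turned this identity into a summation formula on $\A_\G$ itself, as a model for the nonlinear formulae conjectured by Braverman and Kazhdan \cite{BK}. His test functions are orbital integrals which are cuspidal at two places, and the Fourier transform is replaced by the Harish-Chandra transform. He asked for a formula without the local restrictions and for a formula for general $\G$, and he predicted that the latter would need a stable trace formula for $\g$.

The object of this paper is to establish the stable trace formula, and with it the unrestricted summation formula for every $\A_\G$. The test functions form a space $\Sc(\A_\G(\Ad))$ with an automorphism $\HC$. Like the maximal orbital integrals of \cite{Cheng} they are vector-valued, with one component for each Levi subgroup containing the centralizer. Their local components of degree zero are exactly the stable orbital integrals of Schwartz functions.

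\paragraph*{Proposition (4.1.2)}
\emph{There is a unique family of linear forms $S_a$ on $\Sc(\A_\G(\Ad))$, with $S_a$ concentrated at the point $a$ of $\A_\G(F)$ and given by evaluation when $a$ is regular, such that for all $\varphi$}
\[
\sum_{a\in\A_\G(F)}S_a(\varphi)=\sum_{a\in\A_\G(F)}S_a(\HC\varphi),
\]
\emph{with absolute convergence.}

\paragraph*{Proposition (4.1.3)}
\emph{If $f$ transfers to the functions $Z^e$ on the adjoint quotients of the elliptic endoscopic groups $\HH_e$, then $\hat f$ transfers to the functions $\HC Z^e$, and for every $a$, regular or not,}
\[
J_a(f)=\sum_e\frac{|\W_{\HH_e}|}{|\W_\G|}\sum_{b\mapsto a}S_b^{\HH_e}(Z^e).
\]

Here $J_a$ is summed over the pure inner forms of a quasi-split group. Other inner forms are not treated, but every reductive Lie algebra occurs, through its adjoint group. A transfer exists precisely when the weighted orbital integrals of $f$ depend on a parabolic subgroup only through its Levi component, and every Schwartz function has the orbital integrals of such a function (5.1.1). Without this condition $J_a(f)$ is still a finite sum of stable terms (5.2.1).

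For groups the stabilization is due to Arthur \cite{A2} and to M\oe glin and Waldspurger \cite{MW}. It does not involve the Fourier transform on $\g$ and is not used here. For Lie algebras the closest earlier work is \cite{C2}, where Chaudouard deduces from the weighted fundamental lemma the endoscopic identities between Fourier transforms of $p$-adic weighted orbital integrals. The $p$-adic case of (4.1.1) below is a non-invariant counterpart of his theorem, and the global method of proof, with an auxiliary place, comes from \cite{W1} and \cite{C2}. Non-invariant transfer was introduced by Labesse \cite{La}, and Lu \cite{Lu} has carried out a non-invariant comparison for the inner forms of $\mathrm{GL}(n)$. The weighted fundamental lemma is an essential input. It is due to Chaudouard and Laumon \cite{CL} in the split case and to Halleck-Dub\'e, in the recent preprint \cite{HD}, in general; see also \cite{GP}.

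Two devices are introduced. First, Arthur's endoscopic expansion of weighted orbital integrals is rewritten as the degree of a cycle on the dual torus, which reduces its combinatorics to counting the points of an intersection. Second, the conjugates of the discriminant under the Weil representation are shown to generate the unit ideal of the Weyl algebra. This expresses all singular terms through regular ones, and it also yields the archimedean transfer. The idea of playing a support condition against the Fourier transform is familiar from the Jacquet--Rallis trace formula \cite{CZ,BP}.

\section{Preliminaries}

\subsection{Notations and definitions}

\pa{1.1.1}{}
Let $k$ be a number field or a local field of characteristic zero, with absolute Galois group $\Gamma$. The additive character $\psi$ is the standard one of $\mathbb{Q}_v$ or $\Ad_\mathbb{Q}$ composed with the trace. Let $\G$ be a pinned quasi-split connected reductive group over $k$, with Cartan subalgebra $\ft$, cocharacter lattice $X_*$, roots $\Phi\supset\Phi^+$, Weyl group $\W$, and Galois action $\sigma\mapsto\sigma_\G$ on $X_*$. A nondegenerate invariant symmetric form $\langle~,~\rangle$ on $\g$ is part of the data. Put
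\[
\Td=\mathrm{Hom}(X_*,\mathbb{C}^\times),\qquad \A=\A_\G=\ft/\W,\qquad D=\prod_{\alpha\in\Phi}\alpha .
\]
Functions on $\A$ are also regarded as functions on $\g$. Denote by $\Gt$ the product of $\G_\mathrm{sc}$ and a split torus, with Lie algebra identified with $\g$.

\pa{1.1.2}{}
A \emph{point} of $\G$ is an element $x$ of $\ft(\bar k)$ with $D(x)\neq0$ and with image in $\A(k)$. There is a unique action $\rho_x$ of $\Gamma$ on $X_*$, with $\rho_x(\sigma)\in\W\sigma_\G$, such that $x$ is a rational element of the Lie algebra of the corresponding torus $\T_x$. The points with a given $\rho_x$ form the regular part of that Lie algebra. Let $\Td_x$ be the fixed group of $\rho_x$ in $\Td$, let $\Lambda_x$ be the coinvariants of $X_*$ modulo torsion, and put $\fa_x=\Lambda_x\otimes\mathbb{R}$. For a rational subspace $V$ of $\fa_x$, let $\Td_{x,V}$ be the subtorus of $\Td_x^0$ annihilated by $\Lambda_x\cap V$.

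A \emph{flat} is a subspace of $\fa_x$ spanned by images of coroots; the largest is $\fa_x^\G$. The coroots define a hyperplane arrangement in $\fa_x^*$. A facet $\Q$ of this arrangement determines the flat $V_\Q$ spanned by the coroots vanishing on it. The smallest facet is denoted by $\G$, and the others are called proper. Every couple $(x,\Q)$ is $\W$-conjugate to one in which $\Q$ is dominant. In that case $\Q$ defines a standard parabolic subgroup of $\G$ over $k$, and $x$ is a point of its Levi component.

\pa{1.1.3}{}
Let $\mathcal{B}_x$ be the complex algebra with a basis $[V]$ indexed by the flats, where $[V][V']=[V+V']$ if $V\cap V'=0$ and $[V][V']=0$ otherwise. Denote by $\tp$ the coefficient of $[\fa_x^\G]$. A \emph{weighted function} on $\A$ is a $\W$-equivariant assignment
\[
x\longmapsto\varphi(x)=\sum_V\varphi_V(x)[V]\in\mathcal{B}_x .
\]
Its \emph{degree zero part} is $\varphi_0$. For a standard Levi subgroup $\LL$, the constant term $\varphi_\LL$ is obtained by retaining the points and the flats of $\LL$.

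\pa{1.1.4}{}
For $s\in\Td$ let $\Phi_s=\{\alpha:s(\alpha^\vee)=1\}$, with Weyl group $\W_s$. An \emph{endoscopic datum} is a couple $e=(s,\rho)$, where $\rho$ is a continuous action of $\Gamma$ on $X_*$ with $\rho(\sigma)\in\W\sigma_\G$ which fixes $s$ and preserves $\Phi_s\cap\Phi^+$. It defines a pinned quasi-split group $\HH_e$ with roots $\Phi_s$, an invariant form on $\mathfrak{h}_e$ extending the form on $\ft$, and a finite map from $\A_e=\A_{\HH_e}$ to $\A$. The datum is \emph{central} if $\Phi_s=\Phi$. The datum $(1,\sigma_\G)$ is denoted by $1$. For each point $x$ and each $s\in\Td_x$ there is exactly one datum $e(x,s)=(s,\rho)$ with $\rho_x(\sigma)\in\W_s\rho(\sigma)$, that is, such that $x$ is a point of $\HH_e$.

Let $\pi_x$ be the representation $\rho_x$ on the span of $\Phi$, and $\pi_e$ the representation $\rho$ on the span of $\Phi$ modulo that of $\Phi_s$. The datum is \emph{elliptic} if $\pi_e$ has no nonzero invariants.

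\pa{1.1.5}{}
Let $k$ be local. A \emph{form} of $\G$ is a pure inner form $\G_\xi$, $\xi\in H^1(k,\G)$, with a maximal compact subgroup $\K$ of $\G_\xi(k)$, special if $k$ is $p$-adic. Up to conjugacy there are finitely many forms. A \emph{test function} $f$ is a family of Schwartz functions, one on the Lie algebra of each form. Its Fourier transform is defined on each form by
\[
\F f(X)=\gamma\int f(Y)\psi(\langle X,Y\rangle)\,\mathrm{d}Y ,
\]
where $\gamma$ is the Weil index of $\psi(\langle X,X\rangle/2)$ on $\g_\xi(k)$. Lie algebras carry the self-dual measures and groups the corresponding Haar measures. Thus $\F^8=1$.

A \emph{multiplier} is a function on $\A(k)$ which is locally constant if $k$ is $p$-adic, and smooth with all derivatives of polynomial growth if $k$ is archimedean. A \emph{module} is a vector space with an action of the multipliers and an operator $\F$ with $\F^8=1$. A Schwartz function is \emph{regular} if it vanishes near the locus $D=0$ in the $p$-adic case, and to infinite order along it in the archimedean case. Let $\theta_j$ be the characteristic function of $|D|\geq1/j$ in the first case. In the second case let $\theta_j=\eta(jD\bar D)$, where $\eta$ is smooth, zero near $0$, and equal to $1$ on $[1,\infty)$.

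\pa{1.1.6}{}
Let $x$ be a point. The rational orbits above $x$ in the various $\g_\xi(k)$ are in bijection with $H^1(k,\T_x)$, the Kostant section of the pinning serving as base point. Tate--Nakayama duality pairs such an orbit $X$ with each component $\kappa$ of $\Td_x$. The value $\langle X,\kappa\rangle$ is the Langlands--Shelstad transfer factor \cite{Ko}.

The centralizer of $X$ is identified with $\T_x$, and the facets with the parabolic subgroups containing it. Let $\M$ be the smallest Levi subgroup containing it, conjugated into good position relative to $\K$. Let $v_\M^\Q(g)$ be Arthur's weight, the volume of the convex hull of the points $-H_\mathrm{P}(g)$ for $\mathrm{P}\subset\Q$ with Levi component $\M$. It is normalized so that $\Lambda_x\cap V_\Q$ has covolume one. Put
\[
J^\Q(X,f)=|D(X)|^{1/2}\int_{\T_x(k)\backslash\G_\xi(k)}f(g^{-1}Xg)\,v_\M^\Q(g)\,\mathrm{d}g ,
\]
\[
J^\Q(x,\kappa,f)=\sum_{\text{forms}}\sum_X\langle X,\kappa\rangle J^\Q(X,f).
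\]
These are tempered distributions which depend continuously on $x$. When $V_\Q=0$ they are ordinary orbital integrals, denoted by $O(X,f)$ and $O(x,\kappa,f)$. A function on one form is \emph{balanced} if $J^\Q(X,f)$ depends on $\Q$ only through $V_\Q$, and \emph{null} if all $J^\Q(X,f)$ vanish.

For a parabolic subgroup $\Q=\LL\mathrm{N}$ and a smooth function $u$ on $\K$, the map sending $f$ to the function
\[
X\longmapsto\int_\K\int_\mathfrak{n}f\big(h^{-1}(X+U)h\big)u(h)\,\mathrm{d}U\mathrm{d}h \tag{1.1}
\]
on $\mathfrak{l}$ is a morphism of modules. A suitable constant $u$ gives the constant term $f_\Q$, which satisfies $J^\mathrm{R}(X,f)=J^{\mathrm{R}\cap\LL}(X,f_\Q)$ for $\mathrm{R}\subset\Q$. For $y\in\G_\xi(k)$ the \emph{variance formula} expresses $J^\G(X,f^y)-J^\G(X,f)$ as a finite sum of weighted orbital integrals of functions (1.1) on proper Levi subalgebras, with $u$ depending smoothly on $y$. See \cite[\S3.1, \S4.1]{Cheng}.

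\subsection{Quoted results}

\pa{1.2.1}{Proposition} (Chaudouard \cite{C1}; see also \cite[\S2.2]{Cheng})\\
\emph{Let a connected reductive group over a number field $F$ be equipped with an admissible maximal compact subgroup and with Tamagawa measures. There are tempered distributions $J_a$ on its adelic Lie algebra, indexed by $a\in\A(F)$, such that $\sum_aJ_a(f)=\sum_aJ_a(\hat f)$ with absolute convergence. They satisfy the variance formula, with the $J_a$ of proper Levi subgroups in place of weighted orbital integrals, and $J_a(\beta f)=\beta(a)J_a(f)$ for a multiplier $\beta$ at any place. For regular $a$,}
\[
J_a(f)=\sum_X\tau(\T_X)\int_{\T_X(\Ad)\backslash\G(\Ad)}f(g^{-1}Xg)\,v_\M^\G(g)\,\mathrm{d}g ,
\]
\emph{where $X$ ranges over the rational orbits above $a$ and $\tau(\T_X)$ is the Tamagawa number of the centralizer.}

Here $J_a$ is the sum of the distributions $J_\mathfrak{o}$ of \cite{C1} over the classes above $a$. The multiplier property holds because their kernels involve $f$ only on the fiber of $a$.

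\pa{1.2.2}{Proposition} (Harish-Chandra \cite{HC,Va})\\
\emph{The distribution $f\mapsto O(X,\F f)$ is given by an absolutely convergent integral against an invariant function. If $k$ is $p$-adic, the Fourier transform of an invariant distribution whose support has bounded image in $\A(k)$ is a locally integrable function, and a function with vanishing regular orbital integrals is a finite sum of functions $g^y-g$.}

\pa{1.2.3}{Proposition} (Waldspurger \cite{W1} and Ng\^o \cite{Ng}; Chen and Luo \cite{ChL} for $k=\mathbb{R}$)\\
\emph{Let $e=(s,\rho)$ be a local endoscopic datum, and regard $x\mapsto O(x,s\Td_x^0,f)$ as a function on $\A_e(k)$. The corresponding function for $\F f$ is obtained from it by an integral operator which depends only on $\mathfrak{h}_e$ and its invariant form.}

\pa{1.2.4}{Proposition} (Weighted fundamental lemma \cite{CL,HD}, carried to characteristic zero by \cite{W2})\\
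\emph{Let $k$ be $p$-adic with ring of integers $\OO$, let $\G$ be unramified, and let $p$ be large in terms of the root datum. Let $(\M',s_\M)$ be an unramified elliptic endoscopic datum of a Levi subgroup $\M$. Let $\mathsf{r}_{\M'}^\G$ be the sum, with transfer factors, of the $v_\M^\G$-weighted orbital integrals of the characteristic function of $\g(\OO)$. Then}
\[
\mathsf{r}_{\M'}^\G=\sum_s
\frac{|Z(\hat\M')^\Gamma/Z(\hat\M)^\Gamma|}{|Z(\hat\G'_s)^\Gamma/Z(\hat\G)^\Gamma|}\;\mathsf{s}_{\M'}^{\G'_s},
\]
\emph{where $s$ ranges over the elements of $s_\M Z(\hat\M)^\Gamma/Z(\hat\G)^\Gamma$ whose endoscopic group $\G'_s$ is elliptic. The case $\M'=\M$ is the recursive definition of $\mathsf{s}_\M^\G$. Hyperspecial subgroups have volume one here, and the measures on tori and on $\fa_\M^\G$ are the same in all terms.}

\pa{1.2.5}{Proposition} (Levasseur and Stafford \cite{LS1,LS2})\\
\emph{For a complex reductive Lie algebra, the algebra of $\W$-invariant polynomial differential operators on $\ft$ is generated by the invariant polynomials and the invariant operators with constant coefficients. Harish-Chandra's homomorphism onto it, from the invariant operators on $\g$, restricts both kinds of generators to $\ft$, and its kernel annihilates all invariant distributions on any real form.}

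\section{Weighted transfer and the local Schwartz spaces}

In this chapter $k$ is local, and the space $\Sc(\A_\G)$ is defined together with the notion of transfer.

\subsection{Cycles on the dual torus}

\pa{2.1.1}{Definition}
A \emph{layer} at the point $x$ is a coset $C=s\Td_{x,V}$ in $\Td_x$ such that $V$, its \emph{direction}, is spanned by images of coroots of $\Phi_s$. There are finitely many layers. Those of direction $0$ are the components of $\Td_x$, and those through $s$ correspond to the flats of $\HH_{e(x,s)}$. Each component contains layers of each direction $V$, cut out by coroots forming a basis of $V$.

A \emph{cycle} $Z$ is a $\W$-equivariant assignment of a formal sum of layers $Z(x)=\sum_CZ_C(x)[C]$, with complex coefficients, to each point. Its \emph{component} at $e=(s,\rho)$ is the weighted function on the $\G$-regular part of $\A_e$ given by $Z^e_V(x)=Z_{s\Td_{x,V}}(x)$. The cycle \emph{matches} a test function $f$ if for all $x$, $\kappa$ and $\Q$
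\[
J^\Q(x,\kappa,f)=\sum_{C\subset\kappa\text{ of direction }V_\Q}Z_C(x). \tag{2.1}
\]

\pa{2.1.2}{Definition}
The \emph{local Schwartz space} $\Sc(\A_\G)$ is defined by induction on $|\Phi|$. It consists of the components $Z^1$ of those cycles $Z$ for $\Gt$ which match a test function and whose noncentral components $Z^e$ are restrictions of elements of $\Sc(\A_e)$.

For any $\G$, a cycle $Z$ is a \emph{transfer} of $f$ if it matches $f$ and every $Z^e$ is the restriction of an element of $\Sc(\A_e)$. In this case $(f,Z)$ is called a \emph{pair}.

\pa{2.1.3}{Remark}
For $\Gt$ the only layer consisting of central elements is the center of the dual group. Hence $Z^1$ is determined through (2.1) by the weighted orbital integrals of $f$ and the noncentral components. By induction the elements of $\Sc(\A_\G)$ are continuous in $x$, so the extensions in (2.1.2) are unique, and multipliers act on $\Sc(\A_\G)$ and on pairs. A cycle has finitely many distinct components, since $Z^e$ depends only on $\rho$, on $\Phi_s$ and on the component of $s$ in $Z(\hat\HH_e)^\Gamma$. All definitions are compatible with isomorphisms of pinned groups which respect the invariant forms.

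\pa{2.1.4}{Lemma}
\emph{Let finitely many homomorphisms be given from $\Td_x$ to groups of the same kind, with lattices $\Lambda_i$. In the $i$th group let $C_i$ be a coset of direction $V_i$, lying in the component which receives a given component $\kappa$ of $\Td_x$. If $\bigoplus V_i$ maps isomorphically onto a subspace $V$ of $\fa_x$, then the common preimage of the $C_i$ in $\kappa$ consists of $m$ cosets of $\Td_{x,V}$, where $m$ is the index of $\bigoplus(\Lambda_i\cap V_i)$ in $\Lambda_x\cap V$.}

\proof
Modulo $\Td_{x,V}$ the preimage is a translate of a fiber of the isogeny of tori dual to this inclusion of lattices.
\qed

\pa{2.1.5}{Lemma}
\emph{(i) Let $(f,Z)$ be a pair and $\Q$ a standard parabolic subgroup with Levi component $\LL$. The layers of $\LL$ in $Z$ form a transfer $Z_\LL$ of $f_\Q$, and $Z_\LL^{(s,\rho)}=Z^{(sz,\rho)}$ for generic $z\in Z(\hat\LL)^{\Gamma,0}$. In particular $(Z^1)_\LL=Z^{(z,\sigma_\G)}$.}

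\emph{(ii) A pair $(\tilde f,\tilde Z)$ for $\Gt$ induces a pair $(f,Z)$ for $\G$ with $Z^e=\tilde Z^{\tilde e}$, where $\tilde e$ is obtained by restricting $s$ to the coroot lattice. The map $\tilde f\mapsto f$ commutes with $\F$.}

\emph{(iii) If $(f,Z)$ is a pair and $\lambda\in k^\times$, then $f(\lambda\,\cdot)$ has a transfer whose components are nonzero constant multiples of the $Z^e(\lambda\,\cdot)$.}

\proof
(i) A $\G$-regular element of the Kostant section of $\LL$ becomes conjugate to that of $\G$ when the missing simple root vectors are added, and this addition is a conjugation by a unipotent element. So the factors $\langle X,\kappa\rangle$ for $\LL$ and $\G$ agree, and $Z_\LL$ matches $f_\Q$ at $\G$-regular points. The layers of $\LL$ are stable under $z$, and $\Phi_{sz}=\Phi_s\cap\Phi_\LL$, which gives the components. The matching extends by continuity.

(ii) Each form of $\Gt$ defines a form of $\G$ with the same Lie algebra; this defines $f$. Let $Z$ be the inverse image of $\tilde Z$ under $\Td\to\Td_\mathrm{ad}$. The weights for $\G$ and $\Gt$ differ by the index of their lattices in $V_\Q$. By (2.1.4) the same index appears on the right side of (2.1).

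(iii) For $g\in\G_\mathrm{ad}(k)$ and $X\in\g(k)$,
\[
\langle gX,\kappa\rangle=\omega_e(g)\langle X,\kappa\rangle,\qquad e=e(x,s),\quad s\in\kappa. \tag{2.2}
\]
Here $\omega_e$ is the character attached to the central cocycle $\rho(\sigma)(s_\mathrm{sc})/s_\mathrm{sc}$, and $s_\mathrm{sc}\in\hat\G_\mathrm{sc}$ lifts the image of $s$ in $\hat\G_\mathrm{ad}$; see \cite[I.2.7]{MW}. The multiple by $\lambda$ of the Kostant section is conjugate to the Kostant section by an element of $\G_\mathrm{ad}(k)$, which comes from $\G_\mathrm{sc}(k)$ if $\lambda$ is a square. Hence $\langle\lambda X,\kappa\rangle/\langle X,\kappa\rangle$ depends only on $e$ and $\lambda$. The assertion follows by induction on $|\Phi|$.
\qed

\pa{2.1.6}{Remark}
Let $\mu=\nu^2$, where $\nu$ is a linear automorphism of $\g$ commuting with $\G$. By the last argument $\mu$ preserves the factors $\langle X,\kappa\rangle$. It commutes with $\W$ on $\ft$ and induces automorphisms of the same kind of each $\mathfrak{h}_e$. Hence it transports all constructions of this paper from $\langle~,~\rangle$ to $\langle\mu\,\cdot,\mu\,\cdot\rangle$. Every invariant form sufficiently close to $\langle~,~\rangle$ arises in this way.

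\subsection{Regular functions}

A weighted function or a cycle is called regular if its coefficients are regular Schwartz functions on the Lie algebra of each $\T_x$.

\pa{2.2.1}{Lemma}
\emph{On a given form let numbers $c_V(X)$ be assigned to the regular semisimple elements and their flats. Suppose that they are invariant under conjugation and are regular Schwartz functions on each Cartan subalgebra. Then there is a regular function $f$ with $J^\Q(X,f)=c_{V_\Q}(X)$ for all $X$ and $\Q$.}

\proof
Fix a maximal torus $\T$, with $\M$ as in (1.1.6). Fix a flat $V$ of dimension $d$, with Levi subgroup $\LL$. The first claim is that on $\LL(k)$ the function $v_\M^\LL$ is not a linear combination of the $v_\M^\mathrm{R}$ with $\mathrm{R}\neq\LL$.

Choose a parabolic subgroup $\mathrm{P}$ of $\LL$ with Levi component $\M$, and nonzero vectors $U_\alpha$ in its $d$ simple root spaces. Put $g_\lambda=\prod\exp(\lambda U_\alpha)$ and let $|\lambda|\to\infty$. Then $H_\mathrm{P}(g_\lambda)=0$, and $H_{\mathrm{P}'}(g_\lambda)=O(\log|\lambda|)$ for all $\mathrm{P}'$. If $\mathrm{P}'$ is adjacent to $\mathrm{P}$ along $\alpha$, then $H_{\mathrm{P}'}(g_\lambda)=H_{\mathrm{P}'}(\exp\lambda U_\alpha)$ is a multiple of $\alpha^\vee$ of size $\asymp\log|\lambda|$. Thus $v_\M^\LL(g_\lambda)\asymp(\log|\lambda|)^d$, while the other weights are $O((\log|\lambda|)^{d-1})$. This proves the claim.

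For $g\in\LL(k)$ the weight $v_\M^\Q(g)$ equals $v_\M^{\Q\cap\LL}(g)$ if $V_\Q\subset V$, and vanishes otherwise. Hence some finitely supported measure integrates $v_\M^\Q$ to $1$ if $V_\Q=V$ and to $0$ otherwise. As there are finitely many $\Q$, some $b_V\in C_c^\infty(\T(k)\backslash\G_\xi(k))$ has the same property. The map $(X,g)\mapsto g^{-1}Xg$ is a covering of finite degree $n$ over the regular locus. Take the direct image of
\[
n^{-1}|D(X)|^{-1/2}\sum_Vc_V(X)b_V(g)
\]
and sum over the conjugacy classes of $\T$. In the archimedean case the result is a regular Schwartz function, because on the support the derivatives of the local inverses are bounded by powers of $1+\|X\|+|D(X)|^{-1}$.
\qed

\pa{2.2.2}{Corollary}
\emph{Every regular weighted function lies in $\Sc(\A_\G)$, and every regular cycle is a transfer of a regular test function. Every regular balanced function has a transfer. Every regular function has the orbital integrals of a regular balanced function.}

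\proof
By (2.2.1) and Fourier inversion on $H^1(k,\T_x)$, a regular cycle matches a regular test function. A regular $\varphi$ is the component $Z^1$ of the regular cycle $\sum_V\varphi_V[\Td_{x,V}]$ for $\Gt$. The first two assertions follow by induction. The weighted orbital integrals of a regular function are regular Schwartz functions, the weights having logarithmic growth. If $f$ is also balanced, divide $J^\Q(x,\kappa,f)$ equally among the layers in (2.1). The last assertion is a case of (2.2.1).
\qed

\subsection{The basic functions}

In this section $k$, $\G$ and $p$ are as in (1.2.4), and $\langle~,~\rangle$ is perfect on $\g(\OO)$. Such a situation is called \emph{unramified}, even if $k$ is ramified over $\mathbb{Q}_p$. Let $f^0$ be the multiple of the characteristic function of $\g(\OO)$, on the form $(\G,\G(\OO))$, whose orbital integral at the integral points $x$ with $|D(x)|=1$ is $L(1,\pi_x)$. If $k/\mathbb{Q}_p$ is unramified, the multiple is $\mathrm{vol}(\G_\mathrm{sc}(\OO))^{-1}=1+O(q^{-2})$, where $q$ is the order of the residue field.

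\pa{2.3.1}{Lemma}
\emph{There are functions $\phi_\G\in\Sc(\A_\G)$, depending only on $\g(\OO)$ and its invariant form, such that $f^0$ has a transfer $Z^0$ with components $L(1,\pi_e)\phi_{\HH_e}$ for unramified $e$ and zero for ramified $e$. The function $\phi_\G$ is supported on the integral points. There its degree zero part is positive, and $\phi_\G(x)=L(1,\pi_x)[0]$ if $|D(x)|=1$.}

\proof
The stabilizer of $s_\mathrm{sc}$ in $\W$ is $\W_s$. Hence $e$ is ramified exactly when the cocycle defining $\omega_e$ is ramified, that is, when $\omega_e$ is nontrivial on $\G_\mathrm{ad}(\OO)$. By (2.2) this property depends only on $\kappa$. It forces $J^\Q(x,\kappa,f^0)=0$, since $\G_\mathrm{ad}(\OO)$ preserves $f^0$ and the weights. Put $Z^0=0$ on such components.

Let $\kappa$ be any other component, and let $\M\subset\LL$ correspond to the flats $0\subset V$. Then $\Td_x^0=Z(\hat\M)^{\Gamma,0}$, and $\kappa$ defines an unramified elliptic datum $\M'$ of $\M$. A layer $C\subset\kappa$ of direction $V$ defines one of the groups $\LL'$ in the formula (1.2.4) for $\LL$. Put
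\[
n(\LL)=|\pi_0(\Td_x^0\cap Z(\hat\LL)^\Gamma)|
\]
and define $n(\LL')$ likewise. Since $Z(\hat\M)^\Gamma=\Td_x^0Z(\hat\LL)^\Gamma$, and similarly for $\M'$ and $\LL'$, the coefficient in (1.2.4) is $n(\LL)/n(\LL')$, and each term arises from $n(\LL)$ layers. Therefore
\[
\mathsf{r}_{\M'}^\LL=\sum_{C\subset\kappa\text{ of direction }V}n(\LL')^{-1}\mathsf{s}_{\M'}^{\LL'} .
\]
The number $n(\LL')$ is the index in $\Lambda_x\cap V$ of the lattice spanned by the coroots of $\LL'$, so the summand is intrinsic to $\LL'$. Give the tori the measures which are self-dual for an unramified character, and let $Z^0_C$ be the summand divided by $L(1,X^*(\G))$. Then $Z^0$ matches $f^0$. If $\phi_\G$ denotes its component at $1$, the other components are as stated.

It remains to see that $\phi_\G=\phi_{\Gt}\in\Sc(\A_\G)$. Argue by induction on $|\Phi|$. For $\Gt$ the membership holds by definition. For $\G$, the cycle $Z^0$ and the cycle induced from $\Gt$ both match $f^0$, have the same noncentral components, and are invariant under translation by $Z(\hat\G)^\Gamma$. They agree by (2.1). The remaining assertions follow by induction from the corresponding properties of $f^0$.
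\qed

\pa{2.3.2}{Lemma}
\emph{Suppose in addition that $\G$ is split and $k/\mathbb{Q}_p$ is unramified. Let $N\geq1$, and let $y$ and $p^{N+1}z$ be elements of $\ft(\OO)$ on which all roots are units. Let $b$ be the function $\psi(\langle\cdot,z\rangle)$ on $y+p^N\ft(\OO)$, extended by zero. For a function $c$ on $\ft(k)$ let $\beta_c$ be the function on $\A(k)$ equal to $\sum_wc(wx)$ at the split points $x$ and to zero elsewhere, and put $Z_c=\zeta\beta_c[\Td]$, where $\zeta$ is the value of $L(1,\pi_x)$ at split points. Then $\beta_bZ^0=Z_b$, and $\F^{-1}(\beta_bf^0)$ is a regular function with transfer $Z_{\F^{-1}b}$.}

\proof
The first assertion follows from (2.3.1). An element $Y$ of $y+p^N\g(\OO)$ is conjugate to some $Y_0\in y+p^N\ft(\OO)$ under the congruence subgroup of level $N$. Then $Y-Y_0$ lies in $[Y_0,\g]+p^{2N}\g(\OO)$, so $\psi(\langle Y,z\rangle)=\psi(\langle Y_0,z\rangle)$. Thus $\beta_bf^0$ is a multiple of the $\K$-average of the function $\psi(\langle\cdot,z\rangle)$ on $y+p^N\g(\OO)$.

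Its inverse Fourier transform is supported on the $\K$-conjugates of $z+p^{-N}\g(\OO)$. After multiplication by $p^{N+1}$ these elements have split regular semisimple reduction. So only split orbits occur, the orbital integrals run over $\T(k)\K$, and all weights of positive degree vanish. The ordinary orbital integrals are given by the constant term along a Borel subgroup, which commutes with $\F$. The matching cycle is regular, hence a transfer by (2.2.2).
\qed

\section{Regular and singular terms}

In this chapter the regular terms of the trace formula over a number field $F$ are stabilized, and the singular terms are reduced to them.

\subsection{Regular orbits}

\pa{3.1.1}{Definition}
Fix embeddings $\bar F\to\bar F_v$. A \emph{global test function} is a product $f=\bigotimes f_v$ with $f_v=f^0$ for almost all $v$. Each $\xi\in H^1(F,\G)$, with a choice of forms $(\G_{\xi_v},\K_v)$, gives a Schwartz function on $\g_\xi(\Ad)$, the local identifications being chosen so that $\prod\K_v$ is admissible. Finitely many of these functions are nonzero. Denote by $J_a(f)$ the sum of their distributions (1.2.1). The product of the Weil indices is one, so $\sum J_a(f)=\sum J_a(\F f)$.

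The \emph{global Schwartz space} $\Sc(\A_\G(\Ad))$ is the tensor product of the local ones, restricted with respect to the basic functions $\phi_\G$. For a point $x$ over $F$ write
\[
{\prod_v}^*c_v=L^*(1,\pi_x)\prod_vL_v(1,\pi_x)^{-1}c_v ,
\]
where $L^*(1,\pi_x)$ is the leading coefficient of the Artin $L$-function, and $L_v=1$ at infinity. The projection $\fa_{x,v}\to\fa_x$ defines a map $\mathcal{B}_{x,v}\to\mathcal{B}_x$. It sends a flat to its image if the dimension is preserved, and to zero otherwise. The \emph{value} of $\varphi=\bigotimes\varphi_v$ at $x$ is
\[
\varphi(x)={\prod_v}^*\varphi_v(x)\in\mathcal{B}_x .
\]
Almost all factors are $1$. The number $\tp\varphi(x)$ depends only on the image $a$ of $x$ and is written $\tp\varphi(a)$.

A \emph{global pair} is a family of pairs $(f_v,Z_v)$, almost all equal to $(f^0,Z^0)$. For an elliptic datum $e=(s,\rho)$ over $F$ put
\[
Z^e=L(1,\pi_e)\bigotimes_vL_v(1,\pi_e)^{-1}Z_v^e,\qquad \iota_e=|\W_s|/|\W| .
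\]
Sums over $e$ are taken over the elliptic data, with $s$ modulo $Z(\hat\G)^{\Gamma,0}$. By (2.3.1) and Hermite's theorem finitely many $Z^e$ are nonzero.

\pa{3.1.2}{Lemma}
\emph{Let $f$ be a global test function, let $Z_v$ be any cycles, almost all equal to $Z^0$, and let $x$ be a point above $a$. Let $\mathbf{V}=(V_v)$ range over the families of local flats whose direct sum maps isomorphically onto $\fa_x^\G$, and let $m(\mathbf{V})$ be the index in (2.1.4). There are facets $\Q_v$ with flats $V_v$, depending on $\mathbf{V}$, such that}
\begin{align*}
J_a(f)&=\sum_{\kappa\in\pi_0(\Td_x)}\sum_\mathbf{V}m(\mathbf{V}){\prod_v}^*J^{\Q_v}(x,\kappa,f_v), \tag{3.1}\\
\sum_e\iota_e\sum_{b\mapsto a}\tp Z^e(b)&=\sum_{\kappa\in\pi_0(\Td_x)}\sum_\mathbf{V}m(\mathbf{V}){\prod_v}^*\sum_{C_v}Z_{v,C_v}(x). \tag{3.2}
\end{align*}
\emph{Here $\kappa$ also denotes the local component containing it, and $C_v$ ranges over the layers of direction $V_v$ in that component. In particular the two left sides agree for a global pair.}

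\proof
The rational orbits above $a$ in all the $\g_\xi$ form the group $H^1(F,\T_x)$. The Tate--Nakayama sequence
\[
H^1(F,\T_x)\longrightarrow\bigoplus_vH^1(F_v,\T_x)\longrightarrow\pi_0(\Td_x)^*
\]
is exact, and $\tau(\T_x)=|\pi_0(\Td_x)|/|\ker^1(F,\T_x)|$ by Ono's formula. Hence $J_a(f)$ is the sum, over $\kappa$ and over all adelic orbits $(X_v)$, of $\prod\langle X_v,\kappa\rangle$ times the adelic weighted orbital integral. The quotient of the Tamagawa measures accounts for the factors in $\prod^*$, and the weight is normalized by the lattice $\Lambda_x\cap\fa_x^\G$.

The global polytope is the projection to $\fa_x$ of the product of the local polytopes. It is tiled by the projections of one face for each $\mathbf{V}$, and the facets $\Q_v$ labelling these faces are fixed by a generic linear form, independently of the orbit and of the variable of integration. This is Arthur's descent formula \cite[Proposition 7.1]{A1}. The projection multiplies volumes by $m(\mathbf{V})$, which gives (3.1).

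By (2.1.4), $m(\mathbf{V})$ is the number of $s\in\kappa$, modulo $Z(\hat\G)^{\Gamma,0}$, which lie on all the $C_v$. The right side of (3.2) is therefore the sum of $\tp Z^{e(x,s)}(x)$ over those $s\in\Td_x/Z(\hat\G)^{\Gamma,0}$ for which $e(x,s)$ is elliptic. Average over the $|\W|$ points $x$ above $a$. Each couple $(e,b)$ then occurs $|\W_s|$ times.
\qed

\subsection{Singular orbits}

\pa{3.2.1}{Definition}
Let $k$ be archimedean, and regard all groups as real groups. Let $\mathfrak{A}$ be the free product of two copies of the algebra of complex polynomials $P$ on the real vector space $\A(k)$. It acts on every module, the first copy by $P$ and the second by $\F^{-1}P\F$. The same formulae on $\ft$ map $\mathfrak{A}$ to the Weyl algebra of $\ft$. By (1.2.5) the image is the algebra of invariants of the Weyl group. Denote the kernel by $\fk$. Restriction of polynomials carries $\fk$ into the corresponding ideal for every Levi subgroup and every endoscopic group.

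A module is \emph{standard} if it is a quotient of closed submodules of a finite direct sum of Schwartz spaces, on forms of $\g$ and of its iterated endoscopic Lie algebras. It is then a Fr\'echet space.

For $t\in\mathbb{Z}$ put $\gamma_t=\F^{-1}\psi(t\langle X,X\rangle/2)\F$. Conjugation by $\gamma_t$ replaces each coordinate by itself plus a multiple of $t$ times a derivative. Hence $\gamma_tD\gamma_t^{-1}$ is a finite sum of iterated commutators of $D$ with the invariant Laplacian. This sum defines an element $D_t$ of $\mathfrak{A}$ which acts as $\gamma_tD\gamma_t^{-1}$ on every standard module. Its image in the Weyl algebra is
\[
\prod_{\alpha\in\Phi}\alpha_t,\qquad \alpha_t=\alpha+ct\,\partial_\alpha ,
\]
where $c\neq0$ is a constant and $\partial_\alpha$ is the derivative along the vector dual to $\alpha$. Let $r$ be the semisimple rank of $\G$ over $\bar k$.

\pa{3.2.2}{Lemma}
\emph{If $u\in\fk^{r+1}$, then $J^\Q(X,uf)=0$ for all $f$. If $k$ is a completion of $F$, then also $J_a(uf)=0$ for all $a$ and all adelic $f$.}

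\proof
Argue by induction on $r$. For proper $\Q$ use the constant term. Let $J$ be $J^\G(X,\cdot)$, or $J_a$ with the other local components fixed. The maps (1.1) commute with $\mathfrak{A}$. So for $u\in\fk^r$ the variance formula and the inductive hypothesis show that $f\mapsto J(uf)$ is an invariant distribution. An element of $\fk$ acts by an invariant differential operator which, like its transpose, lies in the kernel of Harish-Chandra's homomorphism. Apply (1.2.5).
\qed

\pa{3.2.3}{Lemma} (Partition of unity)\\
\emph{For every $M\geq1$ there are elements $A_t$ of $\mathfrak{A}$ such that}
\[
1\equiv\sum_{t=0}^{|\Phi|}D_t^MA_t\pmod{\fk^{r+1}}. \tag{3.3}
\]

\proof
Suppose that the $D_t^M$ generate a proper right ideal of the Weyl algebra. Then they annihilate a nonzero vector of some simple right module. For each $t$ one of the factors $\alpha_t$ therefore has a nonzero kernel. Since $\mathrm{ad}(\alpha_t)$ is locally nilpotent, the vectors annihilated by a power of $\alpha_t$ form a submodule, so $\alpha_t$ is locally nilpotent on the whole module.

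There are more values of $t$ than roots, so the same $\alpha$ occurs for some $t\neq t'$. As $\langle\alpha,\alpha\rangle\neq0$, the commutator of $\alpha_t$ and $\alpha_{t'}$ is a nonzero scalar. If $v\neq0$ and $v\alpha_t=0$, then $v\alpha_{t'}^n\alpha_t^n$ is a nonzero multiple of $v$ for every $n$. This contradicts the local nilpotence of $\alpha_{t'}$.

Hence $1=\sum D_t^MB_t$ in the Weyl algebra. By averaging, the $B_t$ may be taken invariant, and then they lift to $\mathfrak{A}$. Expand $(1-\sum D_t^MB_t)^{r+1}$ to obtain (3.3).
\qed

\pa{3.2.4}{Proposition} (Reduction to regular terms)\\
\emph{Let $\mathcal{V}$ be a restricted tensor product of modules $\mathcal{V}_v$, whose distinguished vectors are fixed by $\F$ and by $\psi(\langle X,X\rangle/2)$. Suppose that $\mathcal{V}_w$ is standard at an archimedean place $w$. Let $\lambda_a$, for $a\in\A(F)$, be linear forms on $\mathcal{V}/\fk^{r+1}\mathcal{V}$ such that}
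\[
\lambda_a(\beta\varphi)=\beta(a)\lambda_a(\varphi),\qquad
\sum_a|\lambda_a(\varphi)|<\infty,\qquad
\sum_a\lambda_a(\varphi)=\sum_a\lambda_a(\F\varphi) \tag{3.4}
\]
\emph{for all $\varphi$ and all local multipliers $\beta$. Then, with $A_t$ as in (3.3) for $M=1$ at the place $w$, and with $\gamma_t$ acting at all places,}
\[
\sum_a\lambda_a(\varphi)=\sum_{t=0}^{|\Phi|}\ \sum_{a\ \mathrm{regular}}D(a)\,\lambda_a(\gamma_t^{-1}A_t\varphi). \tag{3.5}
\]
\emph{If $\lambda_a=0$ for all regular $a$, then $\lambda_a=0$ for all $a$.}

\proof
The form $\lambda=\sum\lambda_a$ is invariant under $\F$. It is invariant under the adelic multiplier $\psi(t\langle X,X\rangle/2)$, which equals $1$ on $\A(F)$. So it is invariant under $\gamma_t$. By (3.3)
\[
\lambda(\varphi)=\sum_t\lambda(\gamma_tD\gamma_t^{-1}A_t\varphi)=\sum_t\lambda(D\gamma_t^{-1}A_t\varphi),
\]
where $D$ acts at $w$. This is (3.5). Finally $\lambda_a(\varphi)=\lim\lambda(\beta_j\varphi)$, for uniformly bounded multipliers $\beta_j$ tending pointwise to the characteristic function of $a$.
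\qed

\section{The stable trace formula}

In this chapter the Harish-Chandra transform, the Poisson summation formula and the stable trace formula are established by a joint induction.

\subsection{Statements}

\pa{4.1.1}{Proposition} (Harish-Chandra transform)\\
\emph{Let $k$ be local. There are unique linear operators $\HC$ on the spaces $\Sc(\A_\G)=\Sc(\A_{\Gt})$ with the following property: for every $\G$ and every pair $(f,Z)$, the functions $\HC Z^e$ are the components of a transfer of $\F f$. In the unramified situation $\HC\phi_\G$ is a multiple of $\phi_\G(\lambda\,\cdot)$, where $\lambda$ generates the different of $k$, and $\HC\phi_\G=\phi_\G$ if $k/\mathbb{Q}_p$ is unramified.}

It follows that $\HC^8=1$, that $\HC$ commutes with constant terms by (2.1.5), and that it acts on degree zero parts by the integral operator of (1.2.3). The global transform is the tensor product of the local ones.

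\pa{4.1.2}{Proposition} (Poisson summation formula)\\
\emph{There are unique linear forms $S_a=S_a^\G$ on $\Sc(\A_\G(\Ad))$, for $a\in\A_\G(F)$, such that $S_a(\beta\varphi)=\beta(a)S_a(\varphi)$ for all local multipliers $\beta$, such that $S_a(\varphi)=\tp\varphi(a)$ for regular $a$, and such that for all $\varphi$}
\[
\sum_{a\in\A_\G(F)}S_a(\varphi)=\sum_{a\in\A_\G(F)}S_a(\HC\varphi),
\]
\emph{with absolute convergence.}

\pa{4.1.3}{Proposition} (Stable trace formula)\\
\emph{For every global pair $(f,Z)$ and every $a\in\A_\G(F)$,}
\[
J_a(f)=\sum_e\iota_e\sum_{\substack{b\in\A_e(F)\\ b\mapsto a}}S_b^{\HH_e}(Z^e).
\]

\subsection{The local defect}

\pa{4.2.1}{Definition}
Assume the three propositions for all groups with fewer roots than $\G$, over all fields. They will be proved in two stages. In the \emph{first stage} $\G=\Gt$, and a datum is called \emph{known} if it is noncentral. In the \emph{second stage} $\G$ is arbitrary, the propositions have been proved for $\Gt$, and all data are called known. In either stage $\HC$ and $S_b$ are available for the known data.

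A \emph{dual} of a local pair $(f,Z)$ is a cycle $Z'$ with $Z'^e=\HC Z^e$ for all known $e$. Its \emph{defect} is
\[
\delta(x,\kappa)=J^\G(x,\kappa,\F f)-\sum_{C\subset\kappa\text{ of direction }\fa_x^\G}Z'_C(x).
\]

\pa{4.2.2}{Lemma}
\emph{A dual exists. It is unique, except that in the first stage the coefficient of the central layer is arbitrary. If $Z^1=0$ there is a dual with $Z'^1=0$. The equation (2.1) holds for $\F f$ and $Z'$ at every proper facet.}

\proof
For a layer $C$ of direction $V$, choose $s\in C$ with $e=e(x,s)$ known, and put $Z'_C(x)=(\HC Z^e)_V(x)$. This prescription is $\W$-equivariant. Indeed $w$, corrected by an element of $\W_s$, gives an isomorphism of pinned groups from $\HH_{e(x,s)}$ to $\HH_{e(wx,ws)}$.

Let $s'$ be generic in $C$ and put $e'=e(x,s')$. After conjugation by $\W_s$, the group $\HH_{e'}$ is the standard Levi subgroup of $\HH_e$ with flat $V$, and $Z^{e'}$ is the constant term of $Z^e$. Since $\HC$ commutes with constant terms, $Z'_C(x)$ does not depend on $s$. In the same way $Z^1=0$ implies $Z^{e'}=0$ for generic $s'$ on any layer through $1$, which gives the assertion on $Z'^1$.

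A proper facet may be assumed dominant, with Levi subgroup $\LL$. By (2.1.5) the components of $Z'_\LL$ are the transforms of those of $Z_\LL$. By (4.1.1) for $\LL$, the cycle $Z'_\LL$ matches $\F(f_\Q)=(\F f)_\Q$.
\qed

\pa{4.2.3}{Lemma}
\emph{(i) In the unramified situation $(f^0,Z^0)$ has a dual with defect zero, whose components are multiples of those of $Z^0(\lambda\,\cdot)$. It equals $Z^0$ if $k/\mathbb{Q}_p$ is unramified. If $x$ is integral and $\T_x$ is unramified, then $O(x,\kappa,\F f^0)\neq0$ for all $\kappa$.}

\emph{(ii) In the situation of (2.3.2), $Z_b$ is a dual of the pair $(\F^{-1}(\beta_bf^0),Z_{\F^{-1}b})$.}

\emph{(iii) Over any local field, given $x$ and $\kappa$, there is a pair $(f,Z)$ such that $O(x,\kappa',\F f)$ is $1$ for $\kappa'=\kappa$ and $0$ for $\kappa'\neq\kappa$. If $\kappa\neq1$ it may be chosen with $Z^1=0$.}

\proof
(i) The function $\F f^0$ is a multiple of $f^0(\lambda\,\cdot)$. Let $Z'$ be its transfer given by (2.1.5). For known unramified $e$, both $Z'^e$ and $\HC Z^{0,e}$ are multiples of $\phi_{\HH_e}(\lambda\,\cdot)$. Their degree zero parts agree by (1.2.3), so they are equal. For ramified $e$ both vanish. The nonvanishing follows from the positivity in (2.3.1).

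(ii) The component of $Z_c$ at $e$ vanishes unless $\rho$ is trivial. In that case it is, up to a constant independent of $c$, the sum over $w\in\W/\W_s$ of the functions $Z^1_{c\circ w}$ formed for $\HH_e$. So it suffices to prove $\HC Z^1_{\F^{-1}b}=Z^1_b$ for each split group $\widetilde{\HH}$ for which (4.1.1) is available. Apply (4.1.1) to the pair in (2.3.2). The resulting transfer of $\beta_bf^0$ has the same noncentral components as $Z_b$, by induction on the number of roots. By (2.1.3) it equals $Z_b$.

(iii) By (2.2.2) there is a regular $g$ whose $\kappa'$-orbital integrals are supported near the $\W$-orbit of $(x,\kappa)$, with $O(x,\kappa,g)=1$. By (1.2.2) and dominated convergence,
\[
O(x,\kappa',\F\theta_j\F^{-1}g)\longrightarrow O(x,\kappa',g).
\]
There are finitely many $\kappa'$, so some linear combination $h$ of the regular functions $\theta_j\F^{-1}g$ attains the limiting values exactly. Put $Z(y)=\sum_{\kappa'}O(y,\kappa',h)[\kappa']$. By (2.2.2) this is a transfer of some $f$. Since $f$ and $h$ have the same $\kappa'$-orbital integrals, so do $\F f$ and $\F h$ by (1.2.3). If $\kappa\neq1$ the stable orbital integrals of $g$ vanish. By (1.2.3) so do those of $h$, and $Z^1=0$.
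\qed

\subsection{The global argument}

For a global test function $f$ and local cycles $Z_v$, almost all equal to $Z^0$ and with known components in the Schwartz spaces, put
\[
E_a(f,Z)=J_a(f)-\sum_{e\text{ known}}\iota_e\sum_{b\mapsto a}S_b^{\HH_e}(Z^e).
\]
These numbers are absolutely summable, and a multiplier $\beta$ acts on them by $\beta(a)$. Let $(f,Z)$ be a global pair and let $Z'_v$ be duals, almost all equal to $Z^0$. By (1.2.1), and by (4.1.2) for the known data,
\[
\sum_aE_a(f,Z)=\sum_aE_a(\F f,Z'). \tag{4.1}
\]

\pa{4.3.1}{Lemma}
\emph{In the first stage suppose that $Z_v^1=Z_v'^1=0$ at some place. Let $x$ be a point over $F$ with $\fa_x^\G\neq0$. Then}
\[
\sum_{\kappa\in\pi_0(\Td_x)}\sum_vm_v\,\delta_v(x,\kappa){\prod_{w\neq v}}^*O(x,\kappa,\F f_w)=0. \tag{4.2}
\]
\emph{Here $m_v$ is the index of the lattices if $\fa_{x,v}^\G\to\fa_x^\G$ is bijective and is zero otherwise, and the convergence factor at $v$ is retained in the product.}

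\proof
Choose a place $u$ where the pair and its dual are basic, and where (2.3.2) applies with $y=x$. For each $N$ choose $b$ as there and write $\beta_N=\beta_b$. Replace the pair at $u$ by $(\F^{-1}(\beta_Nf^0),Z_{\F^{-1}b})$. By (4.2.3) this has the dual $\beta_NZ^0$.

For the modified global pair every term on the left of (4.1) vanishes. For singular $a$ this is because some $\theta_j$ fixes the pair at $u$. For regular $a$ it is (3.1.2), the central term being zero in the first stage. Hence
\[
\sum_a\beta_N(a)E_a(\F f,Z')=0 .
\]
Let $a_0$ be the image of $x$. Then $|\beta_N|\leq1$ and $|\beta_N(a_0)|=1$, while $\beta_N(a)=0$ for $a\neq a_0$ and large $N$. By dominated convergence $E_{a_0}(\F f,Z')=0$.

Now subtract (3.2) for $Z'$ from (3.1) for $\F f$. By (4.2.2) the terms cancel unless $V_v=\fa_{x,v}^\G$ for some $v$. In that case all other $V_w$ are zero, and what remains is (4.2).
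\qed

\pa{4.3.2}{Lemma}
\emph{Let $(f,Z)$ be a pair over a local field $k$, with a dual $Z'$. Then $\delta(x,\kappa)=0$ in each of the following cases:}
\begin{itemize}
\item[(a)] \emph{in the first stage, if $\kappa\neq1$;}
\item[(b)] \emph{in the first stage, if $\kappa=1$ and $Z^1=Z'^1=0$;}
\item[(c)] \emph{in the second stage.}
\end{itemize}

\proof
If $\fa_x^\G=0$ this is (1.2.3). Assume that $d=\dim\fa_x^\G$ is positive.

The algebraic numbers in $k$ form a dense subfield with the same absolute Galois group, so $\G$ descends to it. By (2.1.6) and by continuity in $x$, the invariant form and the image of $x$ may be assumed to descend as well. All three are then defined over a number field $F_0$ with a completion $F_{0,v_0}=k$. Enlarge $F_0$ inside $k$ until the global and the local images of $\rho_x$ agree.

Let $S$ be a finite set of places of $F_0$, containing $v_0$ and the archimedean places, outside which the situation is unramified, $x$ is integral and $\T_x$ is unramified. By weak approximation and Krasner's lemma there is an extension $F/F_0$ of degree $n\geq3$ in which $v_0$ splits completely, and whose completions above $S-\{v_0\}$ split $\T_x$. Let $\Sigma_0$ be the set of places above $v_0$, and $\Sigma_1$ the set of the other places above $S$. At each place of $\Sigma_0$ the local objects are the given ones over $k$, the group $\Td_x$ is the global one, and $m_v=1$.

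Place the given pair at one place of $\Sigma_0$. At the other $n-1$ places put the pair of (4.2.3)(iii) for $(x,\kappa)$, with a dual whose defect is denoted by $\delta_*$. In case (a) choose this pair and its dual with zero component at $1$. At the places of $\Sigma_1$ put pairs of (4.2.3)(iii) for the unique local component. Elsewhere put the basic pairs, with the duals of (4.2.3)(i). Lemma (4.3.1) applies. Since $n-1\geq2$, every term of (4.2) belonging to a component other than $\kappa$ has a vanishing factor. After division by the nonzero product over the unramified places, (4.2) becomes
\[
\delta(x,\kappa)+O(x,\kappa,\F f)\Big((n-1)\delta_*(x,\kappa)+\sum_{v\in\Sigma_1}m_v\delta_v(x,1)\Big)=0. \tag{4.3}
\]
In case (b), $O(x,1,\F f)=0$ by (1.2.3), and the assertion follows.

Consider (a) and (c), and suppose that $d$ is less than the semisimple rank. Then $m_v=0$ on $\Sigma_1$. Taking the given pair to be the auxiliary one in (4.3) yields $n\delta_*(x,\kappa)=0$. So $\delta(x,\kappa)=0$ for every pair. This covers (a), since for $\Gt$ the group $\Td_x$ is connected when $d$ equals the semisimple rank.

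In the remaining part of (c), the identity (4.3) shows that $\delta(x,\kappa)=c\cdot O(x,\kappa,\F f)$ with $c$ independent of the pair. A pair induced from $\Gt$ by (2.1.5) has defect zero, by (4.1.1) for $\Gt$. By (4.2.3)(iii) for $\Gt$ some such pair has $O(x,\kappa,\F f)\neq0$. Hence $c=0$.
\qed

\pa{4.3.3}{Proof of (4.1.1), (4.1.2) and (4.1.3)}
Consider the first stage. Given a pair, choose the coefficient of the central layer of its dual so that $\delta(x,1)=0$. By (4.2.2) and (4.3.2)(a), $(\F f,Z')$ is a pair, and it depends linearly on $(f,Z)$. By (4.3.2)(b), $Z^1=0$ implies $Z'^1=0$. Hence $\HC Z^1=Z'^1$ is well defined, and it is the only possible definition. Together with (4.2.3)(i) this proves (4.1.1) for $\Gt$.

The local pairs now form a module, and $\Sc(\A_\G)$ is a quotient module, with $\HC$ in the role of $\F$. At an archimedean place both are standard, because by (2.1.3) the pairs are cut out by continuous linear conditions in a finite sum of standard modules. By (2.1.3), (3.2.2) and induction, $\fk^{r+1}$ annihilates $\Sc(\A_\G)$.

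Regard $E_a$ as a linear form on the restricted tensor product of the modules of pairs. It vanishes on the image of $\fk^{r+1}$ by (3.2.2), and it satisfies (3.4) by (4.1). For regular $a$ it equals $\tp Z^1(a)$ by (3.1.2). The kernel of the map $(f,Z)\mapsto Z^1$ onto $\Sc(\A_\G(\Ad))$ is spanned by the tensor products in which one factor is the submodule $\{Z_v^1=0\}$. On each of them the regular $E_a$ vanish, so all $E_a$ vanish by (3.2.4). Therefore $S_a(Z^1)=E_a(f,Z)$ is well defined. This proves (4.1.3) for $\Gt$ and the existence in (4.1.2). The uniqueness is (3.2.4).

In the second stage (4.1.1) follows from (4.2.2) and (4.3.2)(c). The forms $E_a$ again satisfy the hypotheses of (3.2.4), and they vanish for regular $a$ by (3.1.2). Hence they all vanish, which is (4.1.3).
\qed

\pa{4.3.4}{Remark}
If $a$ is regular and elliptic over $F$, then $S_a(\varphi)$ is the regularized product of the stable orbital integrals $\varphi_{v,0}(a)$. For $\mathrm{GL}(n)$ this is the summand of \cite{Cheng}, up to the normalization of measures. The singular terms are not given in closed form, but (3.5) expresses their sum by absolutely convergent series of regular terms.

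\section{Existence of transfer}

In this chapter the functions which admit a transfer are determined, and the stabilization is extended to the remaining ones.

\subsection{Balanced functions}

\pa{5.1.1}{Proposition}
\emph{Fix a form of $\G$ over a local field $k$.}

\emph{(i) A Schwartz function on it has a transfer if and only if it is balanced.}

\emph{(ii) Every Schwartz function on it is the sum of a balanced function and of finitely many functions $g^y-g$ and, for archimedean $k$, derivatives of Schwartz functions along the adjoint action.}

\emph{In particular every stable orbital integral is the degree zero part of an element of $\Sc(\A_\G)$.}

\medskip
Let $\Sc$ be the Schwartz space of the form, and $\NN$ the subspace of null functions. These are the functions with transfer zero, so $\NN$ is a submodule by (4.1.1). A function is balanced exactly when $f_\Q-f_{\Q'}$ is null for all $\Q,\Q'$ with a common Levi component. So the balanced functions form a submodule too. By (1.2.2) so do the functions with vanishing orbital integrals. The proof of (5.1.1) rests on the following lemma.

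\pa{5.1.2}{Lemma}
\emph{Let $\NN\subset\NN_0\subset\NN_1\subset\Sc$ be submodules. Let $\tau:\mathcal{E}\to\NN_1/\NN_0$ be a morphism of modules whose image contains the classes of the regular functions in $\NN_1$. If $k$ is archimedean, suppose that the $\NN_i$ are closed, $\mathcal{E}$ is standard and $\tau$ is continuous. Then $\tau$ is surjective.}

\proof
Let $k$ be $p$-adic. Call a module \emph{good} if it has no nonzero subquotient annihilated by all the $\theta_j$. Good modules are closed under subquotients, extensions and sums. The cokernel of $\tau$ is annihilated by the $\theta_j$, so it suffices to show that $\Sc/\NN$ is good. This is proved by induction for all Levi subalgebras, always with the multipliers of $\G$.

The module of coinvariants of $\Sc$ under conjugation is good. Indeed let $\mathcal{M}_0\subset\mathcal{M}_1$ be submodules of it with $\theta_j\mathcal{M}_1\subset\mathcal{M}_0$ for all $j$. Let $I$ be an invariant distribution vanishing on $\mathcal{M}_0$, let $f$ represent an element of $\mathcal{M}_1$, and let $\beta$ be a compactly supported multiplier with $\beta f=f$. By (1.2.2) the distribution $g\mapsto I(\beta\F^{-1}g)$ is a locally integrable function. It vanishes on $\theta_j\F f$ for all $j$, hence on $\F f$. So $I(f)=0$, and $\mathcal{M}_0=\mathcal{M}_1$.

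The kernel of the map to the coinvariants is the sum of the images of the morphisms $g\mapsto g^y-g$. Fix $y$. By the variance formula, and by taking constant terms, the class of $g^y-g$ modulo $\NN$ is determined by the images of $g$ under finitely many morphisms to the modules $\Sc/\NN$ of proper Levi subalgebras. So these classes form a good module by induction. Hence $\Sc/\NN$ is good.

Let $k$ be archimedean. After dividing $\mathcal{E}$ by the kernel, $\tau$ may be assumed injective. The regular functions in $\NN_1$ form a closed subspace of $\Sc$. By the closed graph theorem the map $\tau^{-1}$ from this subspace to $\mathcal{E}$ is continuous. Given a continuous seminorm $p$ on $\mathcal{E}$, there is thus a Schwartz seminorm $q$ with $p(\gamma_t\tau^{-1}g)\leq q(g)$ for $0\leq t\leq|\Phi|$ and all regular $g\in\NN_1$.

The derivatives of order $m$ of $1-\theta_j$ are $O(j^m)$ times a polynomial, and are supported where $D\bar D\leq1/j$. Hence, for any given Schwartz seminorm and sufficiently large $M$, the functions $(1-\theta_j)D^Mg$ tend to zero in that seminorm for every $g$. This property passes to standard modules. Choose $M$ accordingly for $q$ and for the $p\circ\gamma_t$, and take $A_t$ from (3.3).

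Let $\varepsilon\in\mathcal{E}$, and let $f\in\NN_1$ represent $\tau\varepsilon$. By (3.2.2) and the injectivity of $\tau$, the ideal $\fk^{r+1}$ annihilates $\mathcal{E}$. So $\varepsilon=\sum_t\gamma_tD^M\gamma_t^{-1}A_t\varepsilon$, and
\begin{align*}
p(\varepsilon)&=\lim_jp\Big(\sum_t\gamma_t\theta_jD^M\gamma_t^{-1}A_t\varepsilon\Big)\\
&\leq\lim_j\sum_tq(\theta_jD^M\gamma_t^{-1}A_tf)=\sum_tq(D^M\gamma_t^{-1}A_tf).
\end{align*}
The last expression is a continuous seminorm of $f$. Hence $\tau$ is a topological embedding, and its image is closed. For any $f\in\NN_1$ the classes of $\sum_t\gamma_t\theta_jD^M\gamma_t^{-1}A_tf$ lie in the image, and they approach the class of $f$ in any given seminorm if $M$ is large. So the image is also dense.
\qed

\pa{5.1.3}{Proof of (5.1.1)}
A function with a transfer is balanced, by (2.1) and Fourier inversion in $\kappa$. For the converse apply (5.1.2) to the map from the pairs supported on the given form to the balanced functions modulo $\NN$. Next apply it to the map from the balanced functions to the quotient of $\Sc$ by the functions with vanishing orbital integrals. In both cases the hypothesis is (2.2.2).

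It remains to decompose a function with vanishing orbital integrals. For $p$-adic $k$ this is (1.2.2). For archimedean $k$, let $U_i$ be the vector fields of the adjoint action of a real basis of $\g_\xi(k)$, and let $y_l$ represent the components of $\G_\xi(k)$. Apply (5.1.2) to the map
\[
(g_i,h_l)\longmapsto\sum_iU_ig_i+\sum_l(h_l^{y_l}-h_l)
\]
with values in the functions with vanishing orbital integrals modulo $\NN$. To check the hypothesis, consider the same map on the Schwartz space of $\T(k)\backslash\G_\xi(k)$, for a maximal torus $\T$. Its image is the kernel of the integral, by the de Rham theorem for Schwartz forms on Nash manifolds \cite{AG}. This exactness persists under the completed tensor product with the nuclear space of regular Schwartz functions on the Cartan subalgebra. Taking direct images as in (2.2.1) shows that every regular function with vanishing orbital integrals lies in the image. Since null functions are balanced, (ii) follows.
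\qed

\subsection{Arbitrary Schwartz functions}

\pa{5.2.1}{Corollary}
\emph{Suppose that $H^1(F,\G)\to\prod_vH^1(F_v,\G)$ is injective, and let $f$ be any factorizable Schwartz function on $\g_\xi(\Ad)$. There are finitely many endoscopic groups $\HH_i$ of Levi subgroups of $\G$, and functions $\varphi_i\in\Sc(\A_{\HH_i}(\Ad))$, such that the distributions $J_a$ of the group $\G_\xi$ satisfy}
\[
J_a(f)=\sum_i\sum_{b\mapsto a}S_b^{\HH_i}(\varphi_i),\qquad
J_a(\hat f)=\sum_i\sum_{b\mapsto a}S_b^{\HH_i}(\HC\varphi_i)
\]
\emph{for every $a\in\A_\G(F)$.}

\proof
Decompose $f_v$ by (5.1.1)(ii) at the finitely many places where it is not a multiple of $f^0$, and expand the product. The term which is balanced at all places has a transfer. By the hypothesis $\xi$ is the only global class with its localizations, so (4.1.1) and (4.1.3) give the assertion for this term.

For each other term the variance formula, or its derivative in $y$, expresses $J_a$ through the distributions of proper Levi subgroups, applied to functions of type (1.1). This is compatible with the Fourier transform. These Levi subgroups are pure inner forms of Levi subgroups $\LL$ of $\G$, which inherit the hypothesis because $H^1(F,\LL)\to H^1(F,\G)$ is injective. The corollary follows by induction on the rank.
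\qed

\pa{5.2.2}{Remark}
The product of an adjoint group and a split torus satisfies the Hasse principle, and all of its inner forms are pure. Hence (5.2.1) applies to every reductive Lie algebra over $F$: its trace formula is, term by term, a finite sum of the Poisson summation formulae (4.1.2).

\end{document}
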